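\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}

\title[Power savings for bracket polynomials]{Power savings for sets whose differences avoid a bracket polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h$ be an admissible bracket polynomial with finitely many zeros. We prove that a subset of $\{1,\dots,N\}$ with no non-zero difference $h(n)$ has $O_h(N^{1-c})$ elements. The brackets may be nested, the coefficients are arbitrary real numbers, and $c>0$ depends only on the length of the formula for $h$. For an arbitrary bracket polynomial with algebraic coefficients, we show that a natural local condition is necessary and sufficient for a robust power saving.
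\end{abstract}

\maketitle

\section{Introduction}

Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} showed that a set $A\subseteq\{1,\dots,N\}$ with no non-zero square difference has size $o(N)$. Work of Pintz, Steiger and Szemer\'edi \cite{PSS}, Bloom and Maynard \cite{BM}, and Green and Sawhney \cite{GS} brought the bound down to $Ne^{-c\sqrt{\log N}}$. Two recent preprints of OpenAI prove $|A|\ll N^{1-c}$, first for squares \cite{OA1} and then for every intersective polynomial \cite{OA2}.

The qualitative theorem holds for a much larger class of sequences. The \emph{bracket polynomials}, or integer-valued generalised polynomials, form the smallest ring of functions $\Z\to\Z$ that contains $1$ and $n$ and is closed under the operations
\begin{equation}\label{floor}
(h_1,\dots,h_r)\mapsto\lfloor c_0+c_1h_1+\dots+c_rh_r\rfloor\qquad(c_i\in\R).
\end{equation}
The \emph{admissible} ones form the smallest ideal of this ring that contains $n$ and is closed under \eqref{floor} whenever $0<c_0<1$. They play the role of polynomials with zero constant term. Following Bergelson and H{\aa}land \cite{BH}, recurrence for this class was established by Bergelson, H{\aa}land Knutson and McCutcheon \cite{BHM}, by methods that give no bounds.

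The first bounds are due to Younis \cite{You}. He obtained a power saving for $n\lfloor\beta n\rfloor$ when $\beta$ and $\beta^2$ are irrational and non-Liouville, and for a family of products $Q(n)\lfloor R(n)\rfloor$ under related hypotheses. This leaves out $n\lfloor\sqrt2n\rfloor$, Liouville coefficients, and expressions with several brackets. We treat the whole admissible class. The \emph{length} of a formula is its number of symbols, each real constant counting as one.

\begin{theorem}\label{thm1}
For every $\ell$ there is $c=c(\ell)>0$ with the following property. Let $h$ be given by an admissible formula of length at most $\ell$, and suppose that $h$ has finitely many zeros in $\N$. If $A\subseteq\{1,\dots,N\}$ has no solutions to
\[a-a'=h(n)\]
with distinct $a,a'\in A$ and $n\in\N$, then $|A|\ll_h N^{1-c}$.
\end{theorem}

Thus one absolute exponent serves for all of
\[n\lfloor\beta n\rfloor,\qquad n\lfloor\alpha n\rfloor\lfloor\beta n^2\rfloor,\qquad
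\bigl\lfloor\alpha n\lfloor\beta n^2\rfloor+\gamma n+\tfrac12\bigr\rfloor^2\qquad(\alpha\beta\ne0).\]
The theorem applies to $Q(n)\lfloor R(n)\rfloor$ for every non-constant real polynomial $R$ and every non-zero integer-valued polynomial $Q$ with $Q(0)=0$. It therefore removes all the Diophantine hypotheses from \cite[Theorems 1.1 and 1.2]{You}. It also contains the theorem of \cite{OA1}. Some condition on the zeros is needed, as $n(n-2\lfloor n/2\rfloor)$ shows. We do not obtain a numerical value of $c$.

Our second result drops admissibility. Call a subring of $\R$ \emph{non-Liouville} if, for any $\Q$-independent elements $\beta_1,\dots,\beta_r$ of it, there is $M$ such that $|a\cdot\beta|\gg|a|^{-M}$ for all $a\in\Z^r\setminus\{0\}$. The real algebraic numbers have this property by Liouville's inequality. So does the ring generated by almost every finite tuple of reals, by the Borel--Cantelli lemma. Call $E\subseteq\N$ \emph{thin} if $|E\cap[1,X]|\ll X^{1-\varepsilon}$ for some $\varepsilon>0$.

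\begin{theorem}\label{thm2}
Let $h$ be a bracket polynomial whose coefficients lie in a non-Liouville ring. The following are equivalent.
\begin{enumerate}
\item[(a)] For all $\theta_1,\dots,\theta_r\in\R$ and $\varepsilon>0$, the set of $n\in\N$ with $h(n)\neq0$ and $\max_j\|\theta_jh(n)\|_{\R/\Z}<\varepsilon$ is not thin.
\item[(b)] For every thin $E$, every set of positive upper density has a non-zero difference in $h(\N\setminus E)$.
\item[(c)] For every thin $E$ there is $c>0$ such that every $A\subseteq\{1,\dots,N\}$ with no non-zero difference in $h(\N\setminus E)$ satisfies $|A|\ll_{h,E}N^{1-c}$.
\end{enumerate}
\end{theorem}

For a non-constant ordinary polynomial, (a) says that $h$ has a root modulo every integer. Theorem \ref{thm2} is a quantitative counterpart of the criterion for averaging recurrence of Bergelson, H{\aa}land Knutson and Son \cite[Theorem C]{BHS}.

\subsection{Reflection positivity}
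Younis proves a quantitative van der Corput property, using the fact that his exponential sums have positive real part on the major arcs. For squares there is no such positivity; see \cite{FL} for the van der Corput problem in that case. We use instead the strategy of \cite{OA1,OA2}. There the indicator function of $A$ is replaced by a signed function on a product of finite fields, and this function is measured in a seminorm that comes from a reflection positive law.

The following ideas are taken from those papers: the list of properties required of the law, the moment bound in Lemma \ref{lifts}, the signed kernel in Lemma \ref{pair}, and inclusion--exclusion over exceptional primes. We need them in several dimensions, and we prove all that we use. Our law is a new and smaller one, built from thirteen partitions of a hexagon. The proofs in \cite{OA1,OA2} end by comparing a directed cycle with the ordering of an interval, which does not suffice in several dimensions. We choose an extremal cell instead and apply a Hilbert-valued smoothing estimate, in the spirit of the continuous argument of \cite{KOS}.

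\subsection{Major and minor arcs}
To see where the extra dimensions come from, put $m=\lfloor\sqrt2n\rfloor$. As Ruzsa observed (see \cite[\S1]{You}),
\[2\sqrt2\,nm=(2n^2+m^2)-(\sqrt2n-m)^2.\]
The major arcs for $nm$ are centred on $\Q+\Q\sqrt2$, as shown by Neale \cite{Nea}, and the object to study is the map $\Phi=(nm,\,2n^2+m^2)$ into $\Z^2$.

In general we write $h$ piecewise as a polynomial $F$ on a free nilpotent group, evaluated at lattice points near a one-parameter subgroup. This is a variant of the representation of Bergelson and Leibman \cite{BL}. Like Neale and Younis, we then apply the equidistribution theorem of Green and Tao \cite{GT}. The major arcs correspond to the rational polynomials whose derivative along the subgroup is a multiple of that of $F$, and a basis of these gives a map $\Phi$ into $\Z^d$.

The reflection positive law needs the permitted differences to have positive density in $\F_p^d$. This fails for a curve such as $(n,n^2)$. The main structural point of the paper is that it never fails here: $\Phi$ and its rescalings have Jacobians of full rank (Lemma \ref{ruled}).

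\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$ and $[N]=\{1,\dots,N\}$, and use $\ll$ and $O(\cdot)$ in the usual way. Averages $\E$ and norms $\|\cdot\|_r$ on compact groups and finite sets refer to uniform probability measure. The letter $p$ denotes a prime, $v_p$ its valuation, and $\mu$ the M\"obius function. A \emph{minor} of a polynomial map into $d$-space is a $d\times d$ minor of its Jacobian matrix.

\subsection{Organisation}
Section \ref{back} collects background. Section \ref{equi} represents bracket polynomials on free nilpotent groups, and Section \ref{arcs} determines the major arcs. Section \ref{hex} constructs the law. In Section \ref{pos} we find a difference in $A$ under suitable local conditions. These are verified for Theorem \ref{thm1} in Section \ref{adm} and for Theorem \ref{thm2} in Section \ref{gen}.

\section{Background theory}\label{back}

We argue by contradiction and take an ultraproduct of counterexamples. Dimensions, degrees and implied constants are always standard. Other numbers, sets and functions are internal, except where defined by the following terms, and we omit the stars from ${}^*\Z$ and ${}^*\R$.

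Fix an unbounded real $X>0$. A number $x$ is
\begin{itemize}
\item \emph{tame} if $|x|\le X^{\varepsilon}$ for every standard $\varepsilon>0$;
\item \emph{negligible} if $|x|\le X^{-\varepsilon}$ for some standard $\varepsilon>0$;
\item \emph{null} if $|x|\le X^{-C}$ for every standard $C$.
\end{itemize}
These terms apply to vectors and polynomials coefficientwise. We write $x\simeq y$ if $x-y$ is negligible. An internal set of tame numbers has a tame upper bound, and an internal sum of tamely many negligible terms is negligible.

Let $\F$ be the ring of tame reals modulo the negligible ones. It is the residue field of a convex valuation ring in a real closed field, so it is real closed. It contains the field $\K$ of ratios of tame integers.

We use the Green--Tao theorem \cite[Theorem 2.9]{GT} in the form recorded in \cite[Theorem 2.1]{You}. It says that if a polynomial sequence $(g(n)\Gamma)_{n\in[Y]}$ is not totally $\varepsilon$-equidistributed in a nilmanifold with an $\varepsilon^{-1}$-rational Mal'cev basis, then some non-trivial horizontal character $\chi$ has $|\chi|,\ \|\chi\circ g\|_{C^\infty[Y]}\ll\varepsilon^{-O(1)}$.

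\begin{lemma}[Factorisation of polynomial curves]\label{factor}
Let $G/\Gamma$ be a standard nilmanifold, with $G$ connected and simply connected. Let $g:[0,1]\to G$ be polynomial, with $g(0)$ tame. Then $g=\epsilon g'$, where $\epsilon$ is a tame polynomial and $g'$ is a polynomial with values in a connected subgroup $G'$ defined over $\K$, and
\[\int_0^1\varphi(t,g(t)\Gamma)\,dt\simeq\int_0^1\int_{G'/(G'\cap\Gamma)}\varphi(t,\epsilon(t)x\Gamma)\,dx\,dt\]
for every $\varphi$ on $[0,1]\times G/\Gamma$ of tame Lipschitz norm.
\end{lemma}

\begin{proof}
Take a factorisation with $g'(0)=1$ and $\dim G'$ minimal. By \cite[Appendix A]{GT}, the group $G'$ has a Mal'cev basis of tame height, and its metric agrees with that of $G$ up to tame factors on tame sets. Let $Y$ be sufficiently large in terms of $X$ and the coefficients of $g'$.

If $(g'(n/Y))_{n\in[Y]}$ is totally $\varepsilon$-equidistributed for every non-negligible $\varepsilon$, the formula follows on cutting $[0,1]$ into short intervals. Otherwise there is a tame non-trivial horizontal character $\chi:G'\to\R$ for which $\chi(g'(n/Y))$ has tame smoothness norm. As $Y$ is large, the coefficients of this polynomial in the binomial basis are smaller than $1/2$. The smoothness norm therefore controls their absolute values, and $\chi\circ g'$ is tame. Choose a tame $Z\in\log G'$ with $\chi(\exp Z)=1$. Moving the factor $\exp(\chi(g'(t))Z)$ into $\epsilon$ replaces $G'$ by $\ker\chi$, contrary to minimality.
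\end{proof}

A function $K:\F_p^d\to[0,C]$ is \emph{$C$-quasirandom} if it has mean $1$ and its other Fourier coefficients are at most $Cp^{-1/2}$ in modulus.

\begin{lemma}[Local images]\label{local}
Let $\Theta:\Z_p^\nu\to\Z_p^d$ be a polynomial map over $\Z_p$.
\begin{enumerate}
\item[(i)] Suppose that a minor has valuation $v$ at $\gamma$, and let $b>2v$. Then every point of $\Theta(\gamma)+p^b\Z_p^d$ has a preimage at which this minor has valuation $v$. The uniform measure on this coset is the push-forward of a density of period $p^b$.
\item[(ii)] There are $C,c>0$, depending only on $\nu$, $d$ and $\deg\Theta$, such that the following holds if $p>C$ and some minor is a non-zero polynomial modulo $p$. There is a $C$-quasirandom $K$ such that every $z\in\Z_p^d$ with $K(z)>0$ has a preimage at which this minor is a unit. Moreover $|\E\,e(\xi\cdot\Theta)|\le Cp^{-cj}$ for every $\xi\in\Q^d$ of denominator $p^j$.
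\end{enumerate}
\end{lemma}

\begin{proof}
For (i), append to $\Theta$ the $\nu-d$ coordinates not used in the minor. By Hensel's lemma the resulting map is injective on $\gamma+p^{v+1}\Z_p^\nu$, scales measure by a constant, and covers the coset of $p^{2v+1}\Z_p^\nu$ about the image of $\gamma$.

For (ii), let $K$ be the density of the push-forward of uniform measure on the points of $\F_p^\nu$ where the minor is non-zero. These form a proportion $1-O(1/p)$. B\'ezout's theorem gives $K\ll1$, and Weil's bound along lines controls the Fourier coefficients. The last claim is the standard bound for a complete sum whose phase is non-constant modulo $p$; see \cite[Chapter 2]{ACK}.
\end{proof}

\section{Equidistribution in \texorpdfstring{$G/\Gamma$}{G/Gamma}}\label{equi}

Let $\mathfrak g$ be the free $k$-step nilpotent Lie algebra on letters $Y_1,\dots,Y_s$, where $k\ge2$. We realise it and $G=\exp\mathfrak g$ in the truncated tensor algebra. Write $\langle\mathbf w,x\rangle$ for the coefficient of a word $\mathbf w$ in $x\in G$. The grading gives dilations $x\mapsto\lambda\star x$, and a notion of \emph{weight} for polynomials on $G$. By the shuffle identity, the polynomials of weight at most $j\le k$ are spanned by the functions $\langle\mathbf w,\cdot\rangle$ with $|\mathbf w|\le j$.

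Take a homogeneous basis of the free nilpotent Lie ring beginning with $Y_1,\dots,Y_s$, and multiply it by a sufficiently divisible integer $M=M(k)$. In the resulting exponential coordinates $G=\R^\nu$, the group law and all the $\langle\mathbf w,\cdot\rangle$ have integer coefficients. Put $\Gamma=\Z^\nu$. We regard $a\in\R^s$ as the element $M\sum a_iY_i$ of $\mathfrak g$, and write
\[\partial_aP(x)=\frac{d}{dt}P(x\exp(ta))\Big|_{t=0}.\]
These derivations generate $\mathfrak g$, so a polynomial killed by all of them is constant.

\begin{lemma}[Representation]\label{rep}
Let $h$ be a bracket polynomial of length at most $\ell$. There are $s,k,r\ll_\ell1$, a vector $\alpha\in\R^s$ with $\alpha_1=1$, an integer polynomial $\mathbf F(b_1,\dots,b_r;x)$, and real polynomials $B_l(b_1,\dots,b_{l-1};x)$ for $l\le r$, all of weight at most $k$ in $x$, with the following properties. Each $B_l$ is killed by $\partial_\alpha$. If we define recursively $b_l(x)=\lfloor B_l(b_1(x),\dots,b_{l-1}(x);x)\rfloor$, then
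\[h(\gamma_1)=\mathbf F(b(\gamma);\gamma)\qquad(\gamma\in\Gamma).\]
The entries of $\alpha$ lie in the $\Q$-algebra generated by the coefficients of $h$. If the formula is admissible, then $\mathbf F(b(y);1)=0$ for all $y$ in a neighbourhood of $1\in G$.
\end{lemma}

\begin{proof}
Fix $k$ at least the degree of every subformula with its brackets removed. Given a real polynomial $P$ of weight at most $k$, write $\partial_\alpha P=\sum c_{\mathbf w}\langle\mathbf w,\cdot\rangle$, summing over words shorter than the weight of $P$. For each such word add a new letter $Y_{\mathbf w}$, and extend $\alpha$ by the entry $c_{\mathbf w}/M$. Then $R=\sum\langle\mathbf wY_{\mathbf w},\cdot\rangle$ has $\partial_\alpha R=\partial_\alpha P$. On the larger group we obtain
\begin{equation}\label{split}
P=R+B,\qquad R\text{ integral},\quad R(1)=0,\quad\partial_\alpha B=0.
\end{equation}

Now induct on the formula. The functions $1$ and $n$, sums and products are immediate. For \eqref{floor}, apply \eqref{split} to the coefficient of each monomial in $b$ in $c_0+\sum c_i\mathbf F_i(b;x)$. This gives a decomposition $R(b;x)+B_l(b;x)$, and we take $\mathbf F=R+b_l$.

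The last assertion is preserved by sums and by multiplication by any bracket polynomial. Suppose that it holds for the $\mathbf F_i$ and that $0<c_0<1$. Then $B_l(b(y);1)=c_0$ for $y$ near $1$. As $b(y)$ takes finitely many values on bounded sets, $0<B_l(b(y);y)<1$ on a smaller neighbourhood. There $b_l(y)=0$, as required.
\end{proof}

From now on $g(t)=\exp(t\alpha)$ and $\partial=\partial_\alpha$. Until the end of Section \ref{pos} we assume the following.
\begin{itemize}
\item[(D)] The vector $\alpha$ is tame, and its entries are linearly independent over $\K$ in $\F$. Every polynomial over $\K$ of degree at most $k$ that is negligible at $\alpha$ is null at $\alpha$.
\end{itemize}
A \emph{cutoff} is a function $\phi$ on $[0,1]\times G$ with tame Lipschitz norm and support in a ball of tame radius. Let $\omega:\Gamma\to\mathbb C$ have tame values and a tame period $D$ in each coordinate. For a real polynomial $P$ put
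\[S(\phi,\omega;P)=\int_0^1\sum_{\gamma\in\Gamma}\phi(t,\gamma g(-Xt))\,\omega(\gamma)\,e(P(\gamma))\,dt.\]

\begin{lemma}[Equidistribution]\label{equid}
We have $S(\phi,\omega;0)\simeq(\int\phi)(\E\,\omega)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{factor} to $g(Xt/D)$. If $G'\neq G$, a non-zero linear form $a\in\K^s$ in the first $s$ coordinates vanishes on $G'$. Then $Xa\cdot\alpha$ is tame, contrary to (D). So $G'=G$. Now use the $\Gamma$-invariant function $\varphi(t,x)=\sum_\gamma\phi(t,\gamma(D\star x)^{-1})\omega(\gamma)$ and unfold its integral.
\end{proof}

\begin{lemma}[Lack of cancellation implies structure]\label{weyl}
Let $P$ be a tame polynomial of weight at most $k$. If $S(\phi,\omega;P)$ is not negligible, there is a polynomial $R$ over $\K$ such that $(P-R)(yg(Xt))$ is a tame polynomial in $(t,y)$.
\end{lemma}

\begin{proof}
Expanding $\omega$ in a Fourier series, we may assume that $\omega=1$. Let $\mathcal P$ be the space of real polynomials of weight at most $k$, on which $G$ acts unipotently by $(x\cdot P')(y)=P'(yx)$. The group $\mathcal P\rtimes G$ is nilpotent, and the integer polynomials together with $\Gamma$ generate a lattice in it. The function
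\[\varphi(t,xP')=\sum_\gamma\phi(t,\gamma x^{-1})e(P'(\gamma))\qquad(x\in G,\ P'\in\mathcal P)\]
is right invariant under this lattice. It has tame Lipschitz norm on the quotient, and $S(\phi,1;P)=\int_0^1\varphi(t,g(Xt)P)\,dt$.

Factorise $g(Xt)P=\epsilon(t)g'(t)$ by Lemma \ref{factor}. As in the last proof, $G'$ projects onto $G$. Hence $G'\cap\mathcal P$ is a $G$-invariant subspace. If it is non-zero, it contains a non-zero fixed vector, so it contains the constants. The constant $1/2$ is central and reverses the sign of $\varphi$. This would give $S(\phi,1;P)\simeq0$.

Therefore $G'=\{c(x)x:x\in G\}$ for a polynomial map $c:G\to\mathcal P$ over $\K$ satisfying $c(yx)=c(y)+y\cdot c(x)$. Put $R(x)=c(x)(1)$. Evaluation at $1$ gives $c(x)(y)=R(yx)-R(y)$. Write $\epsilon(t)=P_t\bar\epsilon(t)$ with $P_t\in\mathcal P$ and $\bar\epsilon(t)\in G$. Comparing the $\mathcal P$-components of the factorisation gives
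\[P(yg(Xt))=P_t(y)+R(yg(Xt))-R(y\bar\epsilon(t)).\]
The first and last terms on the right are tame.
\end{proof}

\section{Major and minor arcs}\label{arcs}

Fix a non-constant polynomial $F$ of weight at most $k$ with tame integer coefficients. Let $\mathcal R$ be the space of polynomials $R$ over $\K$ such that $\partial R\simeq\theta\,\partial F$ for some tame $\theta$.

For any $R$ over $\K$, the coefficients of $\partial R$ are $\K$-linear forms in $\alpha$. By (D), $\partial R\simeq0$ forces $R$ to be constant. It follows that $R\mapsto\theta$ embeds $\mathcal R/\K$ in $\F$. It also follows that each non-constant $R\in\mathcal R$ has non-zero homogeneous parts in exactly the same positive weights as $F$. Comparing one non-negligible coefficient of $\partial F$ with that of $\partial R$ shows that $d=\dim(\mathcal R/\K)\le s$.

Choose representatives of a basis with tame integer coefficients, and write
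\[\Phi=(R_1,\dots,R_d),\qquad R_1=F.\]
Define $\theta_j$ as the ratio of the coefficients just compared. Then $\theta_1=1$, the $\theta_j$ are linearly independent over $\K$ in $\F$, and $\partial R_j-\theta_j\partial F$ is null by (D).

Call a polynomial map $\Theta$ on $G$, over any field, \emph{ruled} if there are $s$ linearly independent vectors $a$, over some extension field, for each of which the components of $\partial_a\Theta$ span a space of dimension at most one. The vectors $a$ with this property for $\Phi$ form a cone defined over $\K$. Its linear span is defined over $\K$ and contains the image of $\alpha$ in $\F^s$, so it is the whole space by (D). Thus $\Phi$ is ruled.

Being ruled is preserved by linear maps of the target, and by left translations and dilations of $G$. It is also preserved if $\Theta(1)=0$ and each component is replaced by its lowest homogeneous part. Indeed, suppose that the $\partial_a\Theta_j$ are all multiples of one polynomial. Then the derivatives of the lowest parts are all multiples, possibly zero, of the lowest part of that polynomial.

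\begin{lemma}[Ruled maps have full rank]\label{ruled}
Let $\Theta$ be a ruled map of weight at most $k$, over a field whose characteristic is zero or sufficiently large in terms of $s$ and $k$. If its components are linearly independent modulo constants, then it has a non-zero minor.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. The assertion is then first order, so it suffices to treat characteristic zero. For each of the $s$ vectors $a$ with $\partial_a\Theta\ne0$, write $\partial_a\Theta=P_au_a$ with $P_a$ a polynomial and $u_a$ a constant vector. The $u_a$ span the target. Otherwise a non-trivial combination of the components would be killed by every $\partial_a$, and so be constant.

Suppose that $T\circ\Theta=0$ for a non-zero polynomial $T$ of least degree. Applying $\partial_a$ gives $(u_a\cdot\nabla T)\circ\Theta=0$, so $u_a\cdot\nabla T=0$ by minimality. Hence $T$ is constant, which is absurd. The components are thus algebraically independent, and the Jacobian criterion applies.
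\end{proof}

Let $k'\geq1$ be maximal such that $\partial^{k'}F$ is not negligible. Higher derivatives are null by (D). Define
\[Lz=(X^{-k'}z_1,\ z_2-\theta_2z_1,\ \dots,\ z_d-\theta_dz_1),\qquad\Psi(t,y)=L\Phi(yg(Xt)).\]
Taylor expansion in $t$ gives
\begin{equation}\label{Psi}
\Psi(t,y)\simeq\Bigl(\frac{t^{k'}}{k'!}\partial^{k'}F(y),\ (R_2-\theta_2F)(y),\ \dots,\ (R_d-\theta_dF)(y)\Bigr).
\end{equation}
By Lemma \ref{ruled} the last $d-1$ components have Jacobian of rank $d-1$ over $\F$. Only the first depends on $t$, so $\Psi$ has a non-zero minor over $\F$.

If $\xi\in\Z^d$ and $L^{-T}\xi=(X^{k'}\xi\cdot\theta,\xi_2,\dots,\xi_d)$ is tame, then $\xi$ is tame and $\xi\cdot\theta\simeq0$, so $\xi=0$. By transference for dual lattices,
\begin{equation}\label{fine}
L\Z^d\text{ has a basis of negligible vectors.}
\end{equation}

\begin{lemma}[Major and minor arc estimates]\label{major}
Let $\vartheta\in\R^d$. If $\vartheta=\xi+L^T\zeta$ modulo $\Z^d$, with $\xi\in\K^d$ and $\zeta$ tame, then
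\[S(\phi,\omega;\vartheta\cdot\Phi)\simeq\Bigl(\int\phi\,e(\zeta\cdot\Psi)\Bigr)\,\E_\gamma\,\omega(\gamma)e(\xi\cdot\Phi(\gamma)).\]
For every other $\vartheta$, the left side is negligible.
\end{lemma}

\begin{proof}
The formula is Lemma \ref{equid} for $\phi\,e(\zeta\cdot\Psi)$ and $\omega\,e(\xi\cdot\Phi)$. Suppose that the left side is not negligible, with $\vartheta\in[0,1]^d$. Lemma \ref{weyl} gives $R$ with $(\vartheta\cdot\Phi-R)(yg(Xt))$ tame. Differentiating at $t=0$ gives $\partial R\simeq(\vartheta\cdot\theta)\partial F$. Hence $R$ differs by a constant from $\xi\cdot\Phi$ for some $\xi\in\K^d$. With $\zeta=L^{-T}(\vartheta-\xi)$, the polynomial $\zeta\cdot\Psi$ is then tame. The components of $\Psi$ are linearly independent over $\F$, so $\zeta$ is tame.
\end{proof}

\section{A reflection positive law}\label{hex}

The hexagon $\Z/6\Z$ has three reflections $i\mapsto j-i$ with $j$ odd. Each exchanges two halves consisting of three consecutive vertices. Put
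\[V=(\Z/6\Z)^{10},\qquad m=|V|,\qquad u=(0,\dots,0),\qquad v=(2,\dots,2).\]
A \emph{mirror} $\sigma$ is one of these reflections acting in one coordinate of $V$. A measure $W$ on $\Omega^V$ is \emph{reflection positive} if, for every mirror $\sigma$, it is $\sigma$-invariant and $\int f(x)f(\sigma x)\,dW\ge0$ for every real $f$ depending only on the labels $x_w$ in one half of $V$.

\begin{proposition}\label{law}
Let $K$ be $C$-quasirandom on $\Omega=\F_p^d$, with $p$ sufficiently large in terms of $C$. There is a reflection positive probability measure $W=W^\circ+W^\bullet$ on $\Omega^V$ with the following properties.
\begin{enumerate}
\item[(i)] Both $W^\circ$ and $W^\bullet$ are non-negative, and invariant under translating all labels by the same element.
\item[(ii)] $W^\bullet$ has mass at most $p^{-3}$, and $K(x_v-x_u)>0$ on the support of $W^\circ$.
\item[(iii)] Under $W$, and under $W^\circ$ normalised to have mass $1$,
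\[\bigl\|\E\bigl(f(x_w)\mid(x_{w'})_{w'\neq w}\bigr)\bigr\|_2\le p^{-1/7}\|f\|_2\]
for every $w\in V$ and every $f$ of mean zero on $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Implied constants may depend on $C$. To an arc $\mathsf e$ from a label $x$ to a label $x'$ attach the factor $K_{\mathsf e}=K(x'-x)$. Suppose that boundedly many arcs join two lists $y,y'$ of independent uniform labels, with at most one arc between any two labels. Then
\begin{equation}\label{count}
\E\,f(y)f'(y')\Bigl(\prod_{\mathsf e}K_{\mathsf e}-1\Bigr)\ll p^{-1/2}\|f\|_2\|f'\|_2.
\end{equation}
To see this, remove the arcs one at a time. Once all labels but the two ends of $\mathsf e$ are fixed, the other factors split into bounded functions of each end. The kernel $K_{\mathsf e}-1$ has operator norm $O(p^{-1/2})$, and Cauchy--Schwarz in the fixed labels gives \eqref{count}.

\emph{Construction.} On the hexagon put $i^+=i+2$ for even $i$ and $i^+=i-2$ for odd $i$. This map commutes with the reflections. Call $(i,i')$ a \emph{step} if $i'\in\{i-1,i,i+1,i^+\}$. The pair $(i^+,i)$ is never a step. Folding the hexagon onto one half takes steps to steps.

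We use the discrete partition of the hexagon and twelve others:
\begin{itemize}
\item the three partitions into orbits of a reflection;
\item the two partitions into adjacent pairs;
\item the six partitions into an adjacent pair and its complement;
\item the partition with one class.
\end{itemize}
A choice $\pi=(\pi_1,\dots,\pi_{10})$ of these gives a product partition of $V$. Draw an arc from one class to another if they contain points $w,w'$ such that every $(w_i,w_i')$ is a step, and $w_i'=w_i^+$ for some $i$ with $\pi_i$ discrete. There are no loops or pairs of opposite arcs.

Give the classes independent uniform labels and multiply by $\prod_{\mathsf e}K_{\mathsf e}$. This defines a measure $W_\pi$ on $\Omega^V$, of mass $1+O(p^{-1/2})$ by repeated use of \eqref{count}. Let $W$ be the normalisation of
\[\sum_\pi p^{-\#\{i\,:\,\pi_i\text{ is not discrete}\}/3}\,W_\pi.\]
Let $W^\bullet$ consist of the terms with no discrete $\pi_i$. Its mass is $O(p^{-10/3})$, and every other term has an arc from $u$ to $v$. This proves (i) and (ii).

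\emph{Reflection positivity.} Invariance is clear. By symmetry we may take the mirror in the first coordinate that exchanges $a,b,c=0,1,2$ with $a',b',c'=5,4,3$. Fix $\pi_2,\dots,\pi_{10}$ and $f$, and write $[\pi_1]=\int f(x)f(\sigma x)\,dW_\pi$.

Over each class of $\pi_1$ lies a list of labels, and $f$ is a function of the lists at $a,b,c$. If $\pi_1$ is not discrete, the arcs inside a list always form the same pattern. So do the arcs between two lists whose classes contain adjacent vertices. Let $\Delta(y,y')$ be the product of the factors between two such lists $y,y'$ and of those inside $y'$. Put
\begin{gather*}
f_0(y)=f(y,y,y),\qquad f_1(y)=\E_{y'}f(y,y',y')\Delta(y,y'),\\
f_2(y)=\E_{y'}f(y',y',y)\Delta(y,y').
\end{gather*}
We take inner products with the weight given by the arcs inside $y$. The quantities
\[S_0=[aa'|bb'|cc'],\qquad S_1=[aa'|bcb'c']+[cc'|aba'b']\]
are integrals of squares. Apply \eqref{count} to the arcs that join classes lying wholly on opposite sides of the mirror. Since $\Delta^2\ll\Delta$, we obtain
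\begin{align*}
[aa'|bc|b'c']&=\|f_1\|^2+O(p^{-1/2}S_1),&[bc|aa'b'c']&=\langle f_0,f_1\rangle,\\
[cc'|ab|a'b']&=\|f_2\|^2+O(p^{-1/2}S_1),&[ab|ca'b'c']&=\langle f_0,f_2\rangle,\\
[ab|ca'|b'c']&=\langle f_1,f_2\rangle+O(p^{-1/2}S_1),&[abca'b'c']&=\|f_0\|^2.
\end{align*}
Each of the three cross terms occurs twice, once for each mirror image. The twelve non-discrete partitions therefore contribute
\[S_0+S_1+\|f_0+f_1+f_2\|^2+O(p^{-1/2}S_1)\ge S_0.\]
Because folding preserves steps, every arc for $aa'|bb'|cc'$ is an arc within one half of the discrete partition. So \eqref{count} shows that the discrete partition contributes a square plus $O(p^{-1/2}S_0)$. The weighted total is at least $(p^{-1/3}-O(p^{-1/2}))S_0\geq0$.

\emph{Mixing.} Let $f'$ be a function of the labels other than $x_w$, with norm $1$ for the law in question. We bound the integral of $f(x_w)f'$. In the term with every $\pi_i$ discrete, let $\Delta_w$ be the average over $x_w$ of the product of the factors at $w$. By \eqref{count}, $\|\Delta_w-1\|_2\ll p^{-1/2}$.

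The part of this term where $\Delta_w<1/2$, together with all the other terms, is translation invariant and has mass $O(p^{-1/3})$. By Cauchy--Schwarz it contributes $O(p^{-1/6}\|f\|_2)$. For the rest, the function $f'1_{\Delta_w\ge1/2}\prod_{\mathsf e\not\ni w}K_{\mathsf e}$ has bounded norm for uniform measure. Hence \eqref{count} and $\E f=0$ give a contribution $O(p^{-1/2}\|f\|_2)$. This proves (iii).
\end{proof}

Products of reflection positive measures are reflection positive. For any such measure write $Z((f_w))=\int\prod_wf_w(x_w)\,dW$ and $\|f\|_Z=Z(f,\dots,f)^{1/m}$. We have the chessboard inequality \cite[Theorem 4.1]{FILS}
\begin{equation}\label{chess}
|Z((f_w))|\le\prod_w\|f_w\|_Z
\end{equation}
for real functions. Here is the proof. By homogeneity assume that each $\|f_w\|_Z\le1$, and choose an assignment of these functions to $V$, repetitions allowed, that maximises $|Z|$. By Cauchy--Schwarz, reflecting either half onto the other gives another maximiser. Keeping the halves $\{0,1,2\}$, $\{5,0,1\}$ and $\{3,4,5\}$ in turn, in each coordinate, makes the assignment constant. So the maximum is at most $1$.

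Expanding $Z(f+f',\dots,f+f')$ now shows that $\|\cdot\|_Z$ is a seminorm.

\section{Positivity at major arcs}\label{pos}

We keep the notation of Section \ref{arcs}. Let $U\subseteq\F^{1+\nu}$ be defined by finitely many strict polynomial inequalities in $(t,y)$, including $0<t<1$. A tame point lies \emph{above} $U$ if its image is in $U$. Call $\gamma\in\Gamma$ \emph{visible} if $\gamma=yg(Xt)$ for some $(t,y)$ above $U$. Call $\mathcal E\subseteq\Gamma$ \emph{sparse} if its contribution to $S(|\phi|,1;0)$ is negligible for every cutoff $\phi$.

Suppose that we have a standard integer $C$, a tame integer $H\ge1$, and an internal family of lattices $\Lambda_{p,j}\subseteq\Z_p^d$ for $j\geq0$, with
\[H\Z_p^d\subseteq\Lambda_{p,0},\qquad p^C\Lambda_{p,j}\subseteq\Lambda_{p,j+1}\subseteq p\Lambda_{p,j}.\]
Say that $z\in\Lambda_{p,j}$ is \emph{attained} (at level $j$) if $z=\Phi(\gamma)$ for some $\gamma\in\Z_p^\nu$ at which a minor divides $Hp^{Cj}$. The local conditions are as follows.
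\begin{itemize}
\item[(L1)] The origin is in the closure of $\Psi(U)$ in $\F^d$.
\item[(L2)] Each $\Lambda_{p,j}$ contains a coset of $\Lambda_{p,j+C}$ whose points are attained.
\item[(L3)] For $p>C$ there is a $C$-quasirandom $K_{p,j}$ on $\Lambda_{p,j}/p\Lambda_{p,j}$ such that every $z$ with $K_{p,j}(z)>0$ is attained.
\end{itemize}

\begin{proposition}\label{main}
Assume \textup{(D)} and \textup{(L1)--(L3)}, and let $\mathcal E$ be sparse. Let $N\ge X^{k+1}$, and let $A\subseteq[N]$ have non-negligible density $\delta$. Then $F(\gamma)\in(A-A)\setminus\{0\}$ for some visible $\gamma\notin\mathcal E$.
\end{proposition}

For the rest of this section we assume that there is no such $\gamma$. Fix a standard $p_0\ge\max(C,100)$ beyond which Lemma \ref{local}(ii) and Proposition \ref{law} apply. The letter $q$, with or without decoration, denotes a squarefree integer whose prime factors exceed $p_0$.

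\subsection{The real place}
Remove from $U$ the zeros of $\Psi_1$ and of one non-zero minor of $\Psi$. Then $F(\gamma)\ne0$ for visible $\gamma$, the semialgebraic set $\Psi(U)$ is open, and (L1) still holds.

The curve selection lemma over the real closed field $\F$ \cite[Proposition 8.1.13]{BCR} gives a Nash arc that starts at $0$ and then lies in $\Psi(U)$. Its distance from the complement is a positive semialgebraic function of the parameter $\lambda$, so exceeds a power of $\lambda$ near $0$. We may therefore truncate its Taylor series and add high powers of $\lambda$, to get a polynomial arc $\mathbf c$ with linearly independent components.

Rescale $\lambda$, and compose $L$ with a tame matrix that has tame inverse. This does not affect \eqref{fine} or Lemma \ref{major}. We may then assume that the image of $\mathbf c(\lambda)$ lies in $\Psi(U)$ for all non-negligible $\lambda\in(0,1]$, and that
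\begin{equation}\label{curve}
\mathbf c_i(\lambda)=\lambda^{e_i}+\text{higher terms},\qquad1\le e_1<\dots<e_d,
\end{equation}
with all coefficients in $[-1,1]$.

Call an internal subset of $\R^d$ \emph{attained} if the following holds for some non-negligible $\rho$: every function of tame Lipschitz norm supported within $\rho$ of the set is the push-forward under $\Psi$ of a cutoff supported above $U$. Here functions are regarded as densities. We claim that for every non-negligible $\lambda_0$,
\begin{equation}\label{balls}
\text{the balls of some non-negligible radius about }\mathbf c(\lambda),\ \lambda_0\le\lambda\le1,\text{ are attained.}
\end{equation}
Indeed, lift the polynomials defining $U$, among them the square of the chosen minor. By the inverse function theorem, each $\mathbf c(\lambda)$ has a preimage of size at most $H'$ at which they all exceed $1/H'$, for some tame $H'$. The least such integers $H'$ form an internal set, so one tame $H'$ works for all $\lambda$. The inverse function theorem with these bounds, and a change of variables, give \eqref{balls}.

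\subsection{Blocks and cells}
A \emph{block} $J=(J_\infty,a+\Lambda)$ consists of a product $J_\infty\subseteq[0,1)^d$ of dyadic intervals of non-negligible length and a coset of a lattice $\Lambda\subseteq\Z^d$ of tame index. We identify it with the set of $z\in a+\Lambda$ such that $Lz\in J_\infty$. Put
\[|J|=\frac{\operatorname{vol}J_\infty}{|\det L|\,[\Z^d:\Lambda]}.\]
By \eqref{fine}, this is the number of points of $J$ up to negligible relative error.

A \emph{cell} with levels $j_\infty,(j_p)$ is a block with side lengths $2^{-j_\infty e_i}$ and lattice $\Z^d\cap\bigcap_p\Lambda_{p,j_p}$. Let $I_0$ be a cell with all levels zero. Its points have $|z_1|\le N$. By averaging over $n_0$ we can choose
\[\tilde A=\{z\in\Z^d:z_1+n_0\in A\}\qquad\text{with}\qquad\#(\tilde A\cap I_0)\ge\delta|I_0|/4.\]

For a block $J$ put $\Omega_q=(a+\Lambda)/q\Lambda=\prod_{p\mid q}\Omega_p$. Each $x\in\Omega_q$ determines a block $J_x=(J_\infty,x+q\Lambda)$. Write $x|q'$ for the projection of $x$ to $\Omega_{q'}$, and define
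\[f_{J,q}(x)=\sum_{q'\mid q}\mu(q/q')\frac{\#(\tilde A\cap J_{x|q'})}{|J_{x|q'}|}.\]
This has mean zero in each coordinate $p\mid q$, and we say that it has \emph{modulus} $q$. We view it as a function on $\prod_{p_0<p\le X}\Omega_p$, and set
\[f_J^Q=\sum_{q\le Q}f_{J,q},\qquad f_J^{Q,D}=\sum_{q\le Q,\ (q,D)=1}f_{J,q}.\]
Suppose that $J$ is divided into equal blocks, by cutting $J_\infty$ and passing to a sublattice whose index involves only primes dividing $p_0!D$. Then $f_J^{Q,D}$ is exactly the average of the corresponding functions for the pieces.

\begin{lemma}[Moments and restrictions]\label{lifts}
Let $Q$ be tame and unbounded, and let $r$ be standard.
\begin{enumerate}
\item[(i)] For every set $\mathcal Q$ of moduli at most $Q$, we have $\|\sum_{q\in\mathcal Q}f_{J,q}\|_r\le Q^{o(1)}$.
\item[(ii)] If $q\le Q^{1/2}$ and $x\in\Omega_q$, then $f_J^Q(x,\cdot)-f_{J_x}^{Q,q}$ involves only moduli greater than $Q^{1/2}$, and has $L^r$ norm at most $Q^{o(1)}$.
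\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the sum in (i). By construction, $\|f\|_2^2=|J|^{-1}\sum_{z\in\tilde A\cap J}f(z)$. By \eqref{fine}, $|J|^{-1}\sum_{z\in J}f(z)^2\simeq\|f\|_2^2$. Cauchy--Schwarz gives
\begin{equation}\label{bessel}
\sum_{q\le Q}\|f_{J,q}\|_2^2\le2.
\end{equation}
For coprime $q',q''$ and $x\in\Omega_{q'}$, the definition gives
\begin{equation}\label{fix}
f_{J,q'q''}(x,\cdot)=\sum_{q_1\mid q'}\mu(q'/q_1)f_{J_{x|q_1},\,q''}.
\end{equation}

We may take $r$ even. Put $\Sigma=\sum_{q\le Q}f_{J,q}^2$. Fix the coordinates dividing some $q_0\le Q^r$, and split each modulus into its part dividing $q_0$ and the rest. By \eqref{fix}, \eqref{bessel} and the divisor bound, the conditional mean of $\Sigma$ is at most $Q^{o(1)}$. Expanding all but one factor gives $\E\Sigma^{j+1}\le Q^{o(1)}\E\Sigma^j$ for $j<r/2$. Hence $\|\Sigma^{1/2}\|_r\le Q^{o(1)}$.

Symmetrisation and Bonami's inequality \cite[Theorems 10.42 and 9.21]{OD} give $\|f\|_r\le(2\sqrt r)^{j}\|\Sigma^{1/2}\|_r$ whenever all the moduli have at most $j$ prime factors. Here $j=o(\log Q)$, which proves (i).

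The difference in (ii) is $-\sum_{q'\mid q}\sum_{q''}f_{J,q'q''}(x,\cdot)$, where $Q/q'<q''\le Q$ and $(q'',q)=1$. Apply \eqref{fix} and (i).
\end{proof}

\subsection{Cancellation between two blocks}

\begin{lemma}\label{pair}
Let $J=(J_\infty,a+\Lambda)$ and $J'=(J_\infty',a'+\Lambda)$ be blocks, and let $D$ be a tame multiple of $p_0!H[\Z^d:\Lambda]$. Suppose that $J_\infty'-J_\infty$ is attained. Suppose also that, for each $p\mid D$, every point in the $p$-adic closure of $a'-a+\Lambda$ is a value of $\Phi$ at a point where a minor divides $D$.

For $p\nmid D$, let $K_p'$ be a probability density on $\F_p^d$, supported where $K_{p,0}>0$, whose non-trivial Fourier coefficients are at most $p^{-1/7}$. Then for tame $Q$,
\[\E_{x,x'}f_J^{Q,D}(x)f_{J'}^{Q,D}(x')\prod_{p\le Q,\ p\nmid D}K_p'(x_p'-x_p)\ll Q^{-c},\]
where $c>0$ and the implied constant depend only on $s$ and $k$.
\end{lemma}

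\begin{proof}
By subdividing and averaging, we may assume that $\Lambda=D^3\Z^d$ and that both boxes are cubes of a small non-negligible side $\rho$. Let $0\le\psi\le1$ be a rescaled standard smooth bump that equals $1$ on $J_\infty'-J_\infty$ and is supported on the concentric cube of side $3\rho$. It is the push-forward of a cutoff $\phi$ supported above $U$.

By Lemma \ref{local}(i), there is a density $\omega_0$ of period $D^3$ whose push-forward under $\Phi$ is uniform on $a'-a+D^3\prod_{p\mid D}\Z_p^d$. Likewise, for $p\nmid D$, condition (L3) gives a density $\omega_p$ of period $p$ whose push-forward to $\Z_p^d$ has density $K_p'$. With $q$ running over moduli at most $Q$ and coprime to $D$, put
\begin{align*}
\kappa(z)&=\int_0^1\sum_{\gamma\notin\mathcal E,\ \Phi(\gamma)=z}\phi(t,\gamma g(-Xt))\,\omega_0(\gamma)\sum_q\prod_{p\mid q}(\omega_p(\gamma)-1)\,dt,\\
\kappa'(z)&=\frac{\rho^d}{|J|}\,\psi(Lz)\,1_{a'-a+\Lambda}(z)\sum_q\prod_{p\mid q}(K_p'(z)-1).
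\end{align*}
Our standing assumption implies that $\kappa$ vanishes on $\tilde A-\tilde A$. Writing $\widehat\kappa(\vartheta)=\sum_z\kappa(z)e(\vartheta\cdot z)$, we claim that
\begin{equation}\label{kernels}
\|\widehat\kappa-\widehat{\kappa'}\|_\infty\ll\rho^dQ^{-c}.
\end{equation}

The set $\mathcal E$ has a negligible effect on $\widehat\kappa$. We evaluate $\widehat\kappa$ term by term using Lemma \ref{major}, and $\widehat{\kappa'}$ by Poisson summation, recalling that $L^{-T}\Z^d$ has no non-zero tame vector. Both are negligible off the major arcs.

At $\vartheta=\xi+L^T\zeta$, let $b$ be the part of the denominator of $\xi$ coprime to $D$. For $p\mid b$ let $\xi_p$ be the $p$-primary part of $\xi$, and put $S_p=\E\,e(\xi_p\cdot\Phi)$ and $T_p=\E_zK_p'(z)e(\xi_p\cdot z)$. Up to a negligible error, $\widehat\kappa(\vartheta)$ is $\widehat\psi(\zeta)$, times a factor of modulus at most $1$ from the primes dividing $D$, times
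\[\sum_{q\mid b,\ q\le Q}\ \prod_{p\mid q}(T_p-S_p)\prod_{p\mid b,\ p\nmid q}S_p.\]
The formula for $\widehat{\kappa'}(\vartheta)$ is the same, with each $S_p$ replaced by zero. If $b\le Q$, both sums equal $\prod_{p\mid b}T_p$. In general $T_p=0$ when $p^2\mid b$, so Lemma \ref{local}(ii) and the divisor bound give $\prod_{p\mid b}(|T_p|+2|S_p|)\ll b^{-c}$. This deals with $b>Q$ and proves \eqref{kernels}.

By Parseval's identity, the sum of $\kappa'(z'-z)$ over $z\in\tilde A\cap J$ and $z'\in\tilde A\cap J'$ is $O(\rho^dQ^{-c}|J|)$. This sum is $\rho^d|J|$ times the expression in the lemma.
\end{proof}

\subsection{An extremal cell}
Fix a tame unbounded $Q$ with $H/\delta\le Q^{o(1)}$, and write $f_J=f_J^Q$. For a cell $I$ and $p>p_0$, apply Proposition \ref{law} to $K_{p,j_p}$. By translation invariance this gives measures $W_p,W_p^\circ,W_p^\bullet$ on $\Omega_p^V$. Let $Z_I$ and $Z_I^\circ$ be the multilinear forms of $\bigotimes W_p$ and $\bigotimes W_p^\circ$, taken over $p_0<p\le X$. Put $\|I\|=\|f_I\|_{Z_I}$.

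Every label is uniformly distributed. So H\"older's inequality and Lemma \ref{lifts} give $\|I\|\le Q^{o(1)}$ for every cell. On the other hand, \eqref{chess} with all but one function equal to $1$ gives $\|I_0\|\ge\delta/4$.

The conditional expectation of a function of $x_w$, given the other labels, is a tensor product over $p$. It sends functions of distinct moduli to orthogonal functions. Hence Proposition \ref{law}(iii) gives
\begin{equation}\label{decay}
|Z_I((f_w))|,\ |Z_I^\circ((f_w))|\le Q_1^{-1/7}\prod_w\|f_w\|_{2m}
\end{equation}
whenever some $f_w$ involves only moduli greater than $Q_1$.

Let $\eta>0$ be a small standard number, to be chosen last, and define
\[\operatorname{cost}(I)=2^{\eta(j_\infty+\sum_{p\le p_0}j_p)}\prod_{p>p_0}p^{j_p/m}.\]
Choose a cell $I\subseteq I_0$ of cost at most $Q$ that maximises $\|I\|/\operatorname{cost}(I)$. By the bounds above, it maximises this ratio among all cells in $I_0$. Its cost is $Q^{o(1)}$, and so is the index of its lattice. Write $Z=Z_I$ and $Z^\circ=Z_I^\circ$, and put
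\[M_0=\|I\|^m\geq Q^{-o(1)}.\]

Call a cell $J\subseteq I$ a \emph{refinement} if it has the same levels as $I$ at all $p>p_0$. It then has the same spaces $\Omega_p$. Put $\beta(J)=\operatorname{cost}(J)/\operatorname{cost}(I)$. We claim that for $q\le Q^{1/2}$ and $x\in\Omega_q$,
\begin{equation}\label{spread}
\|f_J(x,\cdot)\|_Z\le(1+o(1))\,q^{1/m}\beta(J)\|I\|.
\end{equation}
By Lemma \ref{lifts}(ii) and \eqref{decay}, we may replace $f_J(x,\cdot)$ by $f_{J_x}^{Q,q}$ with error $O(Q^{-1/(15m)})$. This function is the average of $f_{J''}^{Q,q}$ over the cells $J''\subseteq J_x$ obtained by raising the level by one at each $p\mid q$. Now $f_{J''}^{Q,q}$ is the mean of $f_{J''}$ over the coordinates dividing $q$, so
\[\|f_{J''}^{Q,q}\|_Z^m=Z_{J''}(f_{J''},f_{J''}^{Q,q},\dots,f_{J''}^{Q,q})\le\|J''\|\,\|f_{J''}^{Q,q}\|_Z^{m-1}\]
by \eqref{chess}. Maximality gives $\|J''\|\le q^{1/m}\beta(J)\|I\|$, and \eqref{spread} follows.

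For refinements $J,J'$, put $f_u=f_J$, $f_v=f_{J'}$, and $f_w=f_I$ for all other $w\in V$. With $W_q^\bullet=\bigotimes_{p\mid q}W_p^\bullet$, define
\[\mathcal G(J,J')=\sum_{q\le Q^{1/2}}\mu(q)\int Z\bigl((f_w(x_w,\cdot))_w\bigr)\,dW_q^\bullet(x).\]
The unrestricted sum equals $Z^\circ((f_w))$. By H\"older's inequality its $q$th term is at most $q^{-3}Q^{o(1)}$, so
\begin{equation}\label{GZ}
\mathcal G(J,J')=Z^\circ((f_w))+O(Q^{-1/2}).
\end{equation}

By (L2) and the Chinese remainder theorem, we can choose refinements $I',I''$ as follows. They have the same box as $I$, their levels at $p\le p_0$ are $j_p+C$, and the coset of $I''$ minus that of $I'$ is attained at each such $p$. Identify the box of $I$ with $[0,1)^d$. For $x$ in this cube, let $I_i'(x)$ be the cell with the coset of $I'$ whose box has level $j_\infty+i$ and contains $x$. Define $I_i''(x)$ likewise.

Let $\varsigma$ be the distribution of $(2^{j_\infty e_l}\mathbf c_l(2^{-j_\infty}\lambda))_{l\le d}$, with $\lambda$ uniform in $[\frac1{16d},\frac1{8d}]$. Put
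\[\mathcal I_i=\iint_{x,\,x+z\in[0,1)^d}\mathcal G\bigl(I_i'(x),I_i''(x+z)\bigr)\,dx\,d\varsigma(z).\]
By \eqref{curve}, the domain of integration has measure at least $3/4$. The next two lemmas contradict each other, and so prove Proposition \ref{main}.

\begin{lemma}[Upper bound]
If $2^i$ is tame and sufficiently large, then $\mathcal I_i\ll Q^{-1/8}$.
\end{lemma}

\begin{proof}
Let $J,J'$ be cells occurring in $\mathcal I_i$. By \eqref{balls}, the difference of their boxes is attained once $i$ is large. By \eqref{GZ} it suffices to bound $Z^\circ((f_w))$.

Let $Q'$ be a large standard power of $Q$. By \eqref{decay} and Lemma \ref{lifts}(i), replacing $f_u,f_v$ by $f_J^{Q'},f_{J'}^{Q'}$ costs $Q^{-1/7+o(1)}$. Expand the other $m-2$ functions by modulus. This gives at most $Q^{m-2}$ terms. In each, the product of these $m-2$ factors is bounded by $Q^{o(1)}$ and depends only on coordinates dividing some $q\le Q^m$. We may take $q$ to include every prime above $p_0$ that divides $H$ or the index of the lattice of $I$.

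Condition on all labels at the primes dividing $q$. At each other prime, $(x_u,x_v)$ has a density $K_p'(x_v-x_u)$ under the normalised $W_p^\circ$. By Proposition \ref{law}, this $K_p'$ satisfies the hypotheses of Lemma \ref{pair}. Lemma \ref{lifts}(ii) and \eqref{decay} let us replace the two remaining functions by $f_{J_{x_u}}^{Q',q}$ and $f_{J'_{x_v}}^{Q',q}$, with error $O(Q'^{-1/15})$.

The difference of the cosets of these two blocks is attained at $p\le p_0$, by the choice of $I',I''$. It is attained at $p\mid q$ by Proposition \ref{law}(ii) and (L3). So Lemma \ref{pair} applies, with a tame $D$ having the same prime factors as $p_0!q$. Each term is therefore $O(Q^{o(1)}Q'^{-c})$ for a standard $c>0$ independent of $Q'$. Take $Q'=Q^{m/c}$.
\end{proof}

\begin{lemma}[Lower bound]
If $\eta$ is sufficiently small, there is a standard $i_0$ such that $\mathcal I_i\ge M_0/4$ whenever $i\ge i_0$ and $2^i$ is tame.
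\end{lemma}

\begin{proof}
Choose a mirror that separates $u$ from $v$. Reflection positivity writes $Z$ as an inner product of the tensor products of the functions on the two halves. Taking a direct sum over $q$ and $x$, with weights $W_q^\bullet(x)$, we obtain
\[\mathcal G(J,J')=\langle\mathbf a(J),\mathbf b(J')\rangle\]
in a Hilbert space. Here $\mathbf a(J)$ and $\mathbf b(J)$ depend linearly on $f_J$. By \eqref{chess}, \eqref{spread} and the bound $q^{-3}$ for the mass of $W_q^\bullet$,
\begin{equation}\label{hilb}
\|\mathbf a(J)\|^2,\ \|\mathbf b(J)\|^2\le2\beta(J)^2M_0,\qquad|\mathcal G(J,J')-Z((f_w))|\le\frac2{p_0}\beta(J)\beta(J')M_0.
\end{equation}

Put $\mathbf a_i(x)=\mathbf a(I_i'(x))$ and $\mathbf b_i(x)=\mathbf b(I_i''(x))$, extended by zero outside the cube. For small $\eta$, both are $O(2^{\eta i}M_0^{1/2})$. The difference $\mathbf a_{i+1}-\mathbf a_i$ has mean zero on each box of level $j_\infty+i$, and these boxes have diameter $O(2^{-i})$. By the Poincar\'e inequality and duality, its part with frequencies at most $2^{i/2}$ has $L^2$ norm $O(2^{-i/2}\|\mathbf a_{i+1}-\mathbf a_i\|_2)$. The same holds for $\mathbf b_{i+1}-\mathbf b_i$.

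By \eqref{curve} and van der Corput's estimate for polynomial phases, $\widehat\varsigma(\zeta)\ll|\zeta|^{-2c}$ for some standard $0<c\le1/2$, uniformly in $j_\infty$. Plancherel's theorem gives
\[|\mathcal I_{i+1}-\mathcal I_i|\ll2^{-ci}4^{\eta i}M_0.\]
We require $\eta\le c/4$. There is then a standard $i_0$, independent of $\eta$, such that $|\mathcal I_i-\mathcal I_{i_0}|\le M_0/4$ for $i\ge i_0$.

Consider all refinements $J$ with the same levels as $I'_{i_0}(x)$. Their number is bounded independently of $\eta$, and they have a common value $\beta=\beta(J)$, which tends to $1$ as $\eta\to0$. Let $\mathbf a^1(J)$ be the component $q=1$ of $\mathbf a(J)$. Then $\|\mathbf a^1(I)\|^2=M_0$, and $\|\mathbf a^1(J)\|^2\le\beta^2M_0$ by \eqref{chess} and maximality. Since $\mathbf a^1(I)$ is the average of the $\mathbf a^1(J)$,
\[\E_J\|\mathbf a^1(J)-\mathbf a^1(I)\|^2\le(\beta^2-1)M_0.\]
The same holds for $\mathbf b^1$, and $\langle\mathbf a^1(I),\mathbf b^1(I)\rangle=M_0$. So for small $\eta$ we have $Z((f_w))\ge0.9M_0$ for every pair of these refinements. By \eqref{hilb}, $\mathcal G\ge0.8M_0$ on every such pair, whence $\mathcal I_{i_0}\ge M_0/2$.
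\end{proof}

\section{Admissible bracket polynomials}\label{adm}

Suppose that Theorem \ref{thm1} fails for some $\ell$. For each $j$ there is then a formula $h_j$ that has avoiding sets of size at least $N^{1-1/j}$ for arbitrarily large $N$. Take $N$ large in terms of $h_j$ and pass to an ultraproduct. We obtain $h$ and an avoiding set $A\subseteq[N]$ of density $\delta=N^{-o(1)}$.

Let $G^0$ and $\alpha^0\in\R^{s_0}$ be given by Lemma \ref{rep}. We may assume that some $H_1=N^{o(1)}$ bounds $1/\delta$, the zeros of $h$ in $\N$, the vector $\alpha^0$, the coefficients of $\mathbf F$ and the $B_l$, and the reciprocal of the radius of the neighbourhood in that lemma.

\subsection{The scale}
Consider unbounded $X=N^{o(1)}$ for which $H_1$ is tame. Choose one that maximises the $\K$-dimension of the space of polynomials of degree at most $k$ that are null at $\alpha^0$.

Every polynomial over $\K$ of degree at most $k$ that is negligible at $\alpha^0$ lies in this space. Otherwise, take $X'=X^{o(1)}$ large enough that $H_1$, the height of this polynomial, and the heights of a basis of the space all remain tame. All these polynomials are null at the scale $X'$, which contradicts maximality.

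Let $\mathcal N\subseteq\K^{s_0}$ be the space of linear forms that are null at $\alpha^0$. Let $\mathsf M$ be a tame integer matrix whose columns form a basis of $\mathcal N^\perp$, and write the orthogonal projection of $\alpha^0$ onto their span as $\mathsf M\alpha$. Then $\alpha^0-\mathsf M\alpha$ is null. The entries of $\alpha$ are independent linear forms from $\mathcal N^\perp$ evaluated at $\alpha^0$, so $\alpha$ satisfies (D). The matrix $\mathsf M$ extends to a homomorphism $G\to G^0$ of free nilpotent groups that maps integer points to integer points.

\subsection{The real condition}
For tame $y$ and $0\le t\le1$ we have $\mathsf M(yg(Xt))=y'\exp(Xt\alpha^0)$, where $y'$ differs from $\mathsf My$ by a null vector. The $B_l$ are invariant under the flow, so $b(\mathsf M(yg(Xt)))=b(y')$.

Restrict $y$ to a ball about $1$ of sufficiently small non-negligible radius. Then $\mathbf F(b(y');1)=0$, and each $b_l(y')$ has at most two possible values once the earlier ones are given. Thus $b(y')$ is determined by the signs of at most $2^r$ real polynomials in $(t,y)$. Discard those that vanish identically, and scale the others to have largest coefficient $\pm1$. They remain non-zero over $\F$. Hence, within $0<t<1$ and the ball, one of their strict sign patterns defines a set $U$ with $(0,1)$ in its closure.

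Above $U$ the vector $b$ is constant. Put $F(\gamma)=\mathbf F(b;\mathsf M\gamma)$ and $n(\gamma)=(\mathsf M\gamma)_1$. Then $F(1)=0$, and $F(\gamma)=h(n(\gamma))$ for visible $\gamma$. For such $\gamma$ the number $n(\gamma)-Xt$ is tame and $t$ is non-negligible, so $n(\gamma)>H_1$ and $F(\gamma)\neq0$. Visible points exist by Lemma \ref{equid}, so $F$ is not constant.

Form $\Phi$, choosing the constant terms so that $\Phi(1)=0$. Then $\Psi(0,1)=0$, which proves (L1).

\subsection{The conditions at primes}
Let $i$ be the lowest weight occurring in $F$, and let $\Phi_*$ be the part of $\Phi$ of weight $i$. By Section \ref{arcs}, $\Phi_*$ is ruled and has linearly independent components. By Lemma \ref{ruled}, there is a standard integer point $\gamma_*$ at which $\Phi$ and $\Phi_*$ each have a non-zero minor and $z_*=\Phi_*(\gamma_*)\ne0$. Let $H_0$ be the absolute value of the product of these minors, a non-zero coordinate of $z_*$, and a large standard factorial. Put
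\[\Phi^{(j)}(\gamma)=p^{-ij}\Phi(p^j\star\gamma).\]
This has integer coefficients and is congruent to $\Phi_*$ modulo $p^j$. At $p^j\star\gamma$, each minor of $\Phi$ divides $p^{ijd}$ times the corresponding minor of $\Phi^{(j)}$ at $\gamma$.

If $p\nmid H_0$, take $\Lambda_{p,j}=p^{ij}\Z_p^d$. Lemma \ref{local}(ii), applied to $\Phi^{(j)}$, gives (L3) and hence (L2).

If $p\mid H_0$, put $b_p=2v_p(H_0)+1$ and take
\[\Lambda_{p,j}=p^{i(j+b_p)}\bigl(\Z_pz_*+p^{b_p}\Z_p^d\bigr).\]
For a unit $\lambda$, apply Lemma \ref{local}(i) to $\Phi^{(j+b_p)}$ at $\lambda\star\gamma_*$. It shows that every point of $p^{i(j+b_p)}(\lambda^iz_*+p^{b_p}\Z_p^d)$ is attained, provided that $H$ is a large standard power of $H_0$ and $C$ is large.

Extend $p^{i(j+b_p)}z_*$ to a basis of $\Lambda_{p,j}$ by vectors of $p^{i(j+b_p)+b_p}\Z_p^d$. In this basis, every point whose first coordinate is the $i$th power of a unit is attained. These powers include $1+p^{2v_p(i)+1}\Z_p$, which gives (L2). For $p>k$ they form a union of classes modulo $p$, whose normalised indicator is quasirandom by the bound for Gauss sums. This gives (L3).

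Proposition \ref{main}, with $\mathcal E$ empty, now produces a non-zero difference $h(n(\gamma))$ in $A$. This contradiction proves Theorem \ref{thm1}.\qed

\section{General bracket polynomials}\label{gen}

We turn to Theorem \ref{thm2}. Clearly (c) implies (b). If (a) fails, let $E$ be the thin set in question. The integers $a$ with $\max_j\|\theta_ja\|_{\R/\Z}<\varepsilon/2$ have positive density and violate (b). It remains to deduce (c) from (a).

\subsection{Choosing a piece}
Apply Lemma \ref{rep}, and write its vector as $\mathsf M\alpha$, where $\mathsf M$ is a standard integer matrix and $\alpha$ has $\Q$-independent entries in the $\Q$-algebra generated by the coefficients. By the non-Liouville hypothesis, a polynomial over $\K$ is either zero or non-negligible at $\alpha$. So (D) holds for every unbounded $X$.

The numbers $(\mathsf M\gamma)_1$, for $\gamma\in\Gamma$, form a non-zero subgroup of $\Z$. For each of its finitely many cosets, choose a lattice point $\gamma^0$ of the original group with first coordinate in that coset, and put $n(\gamma)=(\gamma^0\mathsf M\gamma)_1$. The kernel of $x\mapsto(\mathsf Mx)_1$ is a rational subgroup of $G$, so $\Gamma$ meets it cocompactly. Hence each $n$ in the coset equals $n(\gamma_n)$ for some $\gamma_n=y_ng(n)\in\Gamma$, with $y_n$ in a fixed bounded open box.

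On this box, $b(\gamma^0\mathsf My)$ is determined by the signs of finitely many non-zero polynomials killed by $\partial$. The $n$ for which one of them vanishes at $y_n$ form a thin set. Indeed, it then vanishes at $\gamma_ng(-t)$ for all $t\in[n,n+1]$. Apply Lemma \ref{equid} to majorants of a bounded part of its zero set, whose integrals can be made smaller than any given non-negligible number. This shows that the proportion of such $n\le X$ is negligible for every unbounded $X$, as required.

The other $n$ fall into finitely many \emph{pieces}, according to the coset and the sign pattern. Any finitely many of the conditions in (a) are implied by a single one. So one piece contains a solution of every such condition. On this piece $y_n$ lies in a bounded open set $U_0$ defined by strict polynomial inequalities. There is an integer polynomial $F$ such that $h(n(\gamma))=F(\gamma)$ whenever $\gamma\in\Gamma\cap U_0g(\R)$. Since $F$ takes non-zero values divisible by any given integer, it is not constant.

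A polynomial $R$ over $\K$ lies in $\mathcal R$ exactly when the $2\times2$ determinants formed from the coefficients of $\partial R$ and $\partial F$ are negligible, and hence zero. This is a standard rational linear system. We may therefore take $\Phi$ and $\theta$ standard and independent of $X$, with $\partial R_j=\theta_j\partial F$.

\subsection{Local zeros}
For each factorial $D$, choose $n$ in our piece with $\|\theta_jh(n)/D\|_{\R/\Z}<D^{-2}$ for all $j\le d$. Thus $\theta_jF(\gamma_n)=Da_j+O(1/D)$ for some integers $a_j$, and $F(\gamma_n)=Da_1$. The integers
\[R_j(\gamma_n)-Da_j=(R_j-\theta_jF)(y_n)+O(1/D)\]
are bounded. Pass to a subsequence on which they are constant, and subtract these constants from the $R_j$. This leaves $F$ unchanged.

Now $\Phi(\gamma_n)\equiv0\pmod D$ and $(R_j-\theta_jF)(y_n)\to0$. By \eqref{Psi}, with $t\to0$, and Tarski's transfer principle, (L1) holds for $U=(0,1)\times U_0$. By compactness, $\Phi$ has a zero $\gamma^{(p)}\in\Z_p^\nu$ for every prime $p$.

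\subsection{The conditions at primes}
For large $p$, let $\Lambda_{p,j}$ be the $\Z_p$-span of the coefficient vectors of the polynomial map
\[\gamma\mapsto\Phi\bigl(\gamma^{(p)}(p^j\star\gamma)\bigr).\]
This map has no constant term, so $p^k\Lambda_{p,j}\subseteq\Lambda_{p,j+1}\subseteq p\Lambda_{p,j}$. Modulo a large prime, the components of $\Phi$ remain linearly independent up to constants, so $\Lambda_{p,0}=\Z_p^d$.

Write the map in a basis of $\Lambda_{p,j}$, and call it $\Theta$. By construction its components are linearly independent modulo $p$. The $s$ vectors showing that $\Phi$ is ruled may be chosen with algebraic integer entries. They serve for $\Theta$ too, and they stay independent modulo the primes above a large $p$. Hence $\Theta$ is ruled modulo $p$. Lemmas \ref{ruled} and \ref{local}(ii) now give (L3) and (L2). Here we use the chain rule: where $\Theta$ has a unit minor, some minor of $\Phi$ divides $[\Z_p^d:\Lambda_{p,j}]$, and hence $p^{kdj}$.

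For each of the finitely many other primes, choose $\Q_p$-linear coordinates on the target in which the components of $\Phi(\gamma^{(p)}\,\cdot)$ have linearly independent lowest parts. Let these have weights $i_1,\dots,i_d\geq1$, and put $T=\operatorname{diag}(p^{i_1},\dots,p^{i_d})$. As $j\to\infty$, the maps $T^{-j}\Phi(\gamma^{(p)}(p^j\star\gamma))$ converge to the map formed by the lowest parts. That map is ruled, so it has a non-zero minor.

By Hensel's lemma there are a ball $\mathcal B$ and an integer $j_1$ such that, for $j\ge j_1$, every point of $T^j\mathcal B$ is a value of $\Phi$ with a minor of valuation $O(j)$. Let $\Lambda$ be a ball about the origin containing $\mathcal B$, increase $j_1$ until $T^{j_1}\Lambda\subseteq\Z_p^d$, and take $\Lambda_{p,j}=T^{j+j_1}\Lambda$. Then (L2) holds for sufficiently large standard $C$ and a suitable standard $H$. We take $C$ larger than all these primes.

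Finally, suppose that (c) fails for a thin set $E$. An ultraproduct of counterexamples gives $A\subseteq[N]$ of density $\delta=N^{-o(1)}$. Choose an unbounded $X=N^{o(1)}$ for which $\delta$ is non-negligible.

The set $\mathcal E=\{\gamma:n(\gamma)\in E\}$ is sparse. Indeed, on the support of a cutoff $n(\gamma)-Xt$ is tamely bounded, so $\mathcal E$ contributes only for a set of $t$ of negligible measure, and for each $t$ only tamely many $\gamma$ contribute. Proposition \ref{main} gives a visible $\gamma\notin\mathcal E$ such that $h(n(\gamma))=F(\gamma)$ is a non-zero difference in $A$. As $n(\gamma)>0$, this is a contradiction, and Theorem \ref{thm2} follows.\qed

\end{document}
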